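# Hadwiger's conditions for equidecomposability and the values of the Dehn invariants

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Two polyhedra in $\mathbb R^n$ are *equidecomposable* if they can be cut into finitely many convex polytopes that are congruent in pairs. The obstructions to this are the simple, isometry invariant valuations, with no continuity assumed. In $\mathbb R^3$ Dehn found an obstruction other than volume, built from edge lengths and from dihedral angles taken in $\Theta=\mathbb R/\pi\mathbb Q$.

In 1954 Hadwiger [H] carried Dehn's construction to all dimensions by iterating it. For a convex polytope $P\subset\mathbb R^n$ and $0\le 2k<n$ put
$$\Phi_k(P)=\sum \operatorname{vol}(F_k)\otimes\alpha_k\otimes\dots\otimes\alpha_1\in\mathbb R\otimes\Theta^{\otimes k}.$$
The sum runs over chains of faces $P=F_0\supset\dots\supset F_k$ with $\dim F_l=n-2l$, and $\alpha_l$ is the dihedral angle of $F_{l-1}$ along $F_l$. Tensor products are over $\mathbb Q$. Hadwiger's real functionals arise by applying $\mathbb Q$-linear maps $\Theta\to\mathbb R$ to the factors.

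Equidecomposable polyhedra have equal $\Phi_k$ for all $k$. These are *Hadwiger's conditions*. They are sufficient for $n=3$ by Sydler [Sy] and for $n=4$ by Jessen [J2]. Their sufficiency for $n\ge5$ has remained an open problem; see [B], [Mc-Sch] and, for more recent accounts, [L-L], [G-I]. We settle it.

THEOREM A. *Hadwiger's conditions are not sufficient in any dimension $n\ge5$. Specifically, let $\mu=(2+\sqrt5)^{1/2}$ and*
$$T=\{y\in\mathbb R^5:\ 1\ge y_1\ge y_2\ge\mu y_3\ge y_4\ge y_5\ge0\}.$$
*All dihedral angles of $T\times[0,1]^{n-5}$ are rational multiples of $\pi$, so it has the same $\Phi_k$ as a cube of equal volume. It is not equidecomposable with a cube.*

To see the extent of the failure we use the finer invariants introduced by Sah [Sa]. Let $S_j$ be the reduced scissors congruence group of $j$-dimensional cones (Definition 2.1), and let $N(F)$ be the normal cone of $P$ at a face $F$. The Dehn invariant of codimension $j$ is
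$$\Psi_j(P)=\sum_{\operatorname{codim}F=j}\operatorname{vol}(F)\otimes[N(F)]\in\mathbb R\otimes S_j .$$
It is defined on the scissors congruence group $\mathcal P_n$ of $\mathbb R^n$ and vanishes for odd $j$.

Which values does $\Psi_j$ take? Jessen [J1] answered this for $j=2$ in terms of the Kähler differentials $\Omega^p=\Omega^p_{\mathbb R/\mathbb Q}$: the only constraint is an algebraic form of Schläfli's formula. That formula gives an operator $\delta$ in every codimension, written out in (2.3).

THEOREM B. *Let $j\ge2$ be even and $n\ge 3j/2$. Then the sequence*
$$\mathcal P_n\xrightarrow{\Psi_j}\mathbb R\otimes S_j\xrightarrow{\delta}\Omega^1\otimes S_{j-2}\xrightarrow{\delta}\Omega^2\otimes S_{j-4}\to\dots\to\Omega^{j/2}\to0$$
*is exact.*

For $j<n<3j/2$ we determine the image only modulo products of cones (Proposition 4.1). For $n\ge6$, Theorem B identifies exactly what Hadwiger's conditions miss in codimension four (Corollary 5.2). The simplex $T$ is treated by a direct computation, which also reaches $n=5$.

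One step in the proof of Theorem B (Proposition 3.2) parallels Alesker's classification of rotation invariant polynomial valuations [A]. He passes to the leading coefficient under translations and restricts it by equivariance. He then subtracts an explicit example with the same leading coefficient, which lowers the degree. Here we encode a linear relation among Dehn invariants by one function on the line, whose translates differ from it by polynomials. A similar argument applies to this function, with dilations in place of rotations, and needs no continuity.

Several ideas are borrowed as follows. Testing a relation on orthoschemes is Jessen's approach for $j=2$. The description of orthoschemes by points on a projective line is classical, and is used systematically by Rudenko [R]. Dupont and Sah [Du-S] detected spherical tetrahedra with rational angles by Galois conjugation, and Proposition 5.1 is an instance of their argument. Both theorems are in line with Goncharov's conjectures on Euclidean Dehn complexes [Go]. Whether Sah's invariants are complete (cf. [C-Z]) is a separate question, not treated here.

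Section 2 collects known facts, and Section 3 treats functions on the line. Theorem B is proved in Section 4 and applied in Section 5. Theorem A is proved in Section 6. Two questions close the paper.

## 2. Preliminaries

All groups are regarded as discrete.

*Definition* 2.1. Let $W$ be a Euclidean space of dimension $w$. The $\mathbb Q$-vector space $\operatorname{St}(W)$ is generated by classes $[C]$ of polyhedral convex cones $C\subset W$, with the relations

- $[C]=0$ if $\dim C<w$ or if $C$ contains a line;
- $[C]=[C\cap H^+]+[C\cap H^-]$ for every linear hyperplane $H$.

Identifying congruent cones gives the quotient $S_w$. We put $S_0=\mathbb Q$ and $S=\bigoplus_w S_w$.

The next two theorems are standard; see [Sa], [Du1], [Du2].

THEOREM 2.2. (a) *The orthogonal product of cones makes $S$ a commutative graded algebra. One has $S_w=0$ for odd $w$, and the angle identifies $S_2$ with $\Theta$.*

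(b) *Passing to the polar cone is a linear involution of $S_w$.*

(c) *There is a linear map $\Delta:S_w\to\Theta\otimes S_{w-2}$ with $\Delta[C]=\sum\alpha(C',C)\otimes[C']$. Here $C'$ runs over the faces of codimension two, and $\alpha(C',C)$ is the dihedral angle.*

(d) *$\Psi_j$ defines a homomorphism $\mathcal P_n\to\mathbb R\otimes S_j$.*

Part (d) is usually stated with inner angles, which is equivalent by (b). The definition of $\Psi_j$ gives
$$\Psi_j(P\times Q)=\sum_i\Psi_i(P)\Psi_{j-i}(Q),\qquad\text{hence}\qquad\Psi_j(P\times[0,1])=\Psi_j(P).\tag{2.1}$$
Also $\Psi_j$ is homogeneous of degree $n-j$. Its image is therefore a real subspace when $j<n$.

Let $\operatorname{or}(W)$ be the rational orientation line of $W$. For a basis $v_1,\dots,v_w$, let $(v_1,\dots,v_w)\in\operatorname{St}(W)\otimes\operatorname{or}(W)$ be the class of the cone it generates, with the orientation it defines. Dependent vectors give the symbol $0$. The symbol is alternating and depends only on the lines $\mathbb Rv_k$.

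THEOREM 2.3. *Any nonzero vectors $v_0,\dots,v_w\in W$ satisfy*
$$\sum_k(-1)^k(v_0,\dots,\widehat{v_k},\dots,v_w)=0.\tag{2.2}$$
*Put $L_w=\bigoplus\operatorname{St}(W)\otimes\operatorname{or}(W)$, summed over the $w$-dimensional subspaces of $\mathbb R^n$, where $n\ge1$. The simplicial boundary of symbols defines an exact sequence of $\mathrm O(n)$-modules*
$$0\to L_n\to\dots\to L_1\to L_0=\mathbb Q\to0.$$

For an angle $\alpha$ put $\vartheta(\alpha)=\cos\alpha\,d(\sin\alpha)-\sin\alpha\,d(\cos\alpha)\in\Omega^1$. This is an additive map $\Theta\to\Omega^1$, and $d(\cos\alpha)=-\sin\alpha\,\vartheta(\alpha)$. For $\omega\in\Omega^p$, with $\Omega^0=\mathbb R$, define
$$\delta(\omega\otimes[C])=\sum_{C'}\omega\wedge\vartheta(\alpha(C',C))\otimes[C'].\tag{2.3}$$
On $\mathbb R\otimes S$ this is an $\mathbb R$-linear derivation, because an orthogonal product has a right angle along each product of two facets.

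LEMMA 2.4. *$\delta\Psi_j=0$.*

*Proof.* Let $G$ be a face of $P$ of codimension $j-2$. Let $u_a$ be the outer unit normals of its facets $G_a$. For each face $F_{ab}=G_a\cap G_b$ of codimension two in $G$, let $\beta_{ab}$ be the angle between $u_a$ and $u_b$. This is also the dihedral angle of $N(F_{ab})$ along $N(G)$. So it suffices to show that $\sum\operatorname{vol}(F_{ab})\vartheta(\beta_{ab})=0$.

Write $u_b=\cos\beta_{ab}\,u_a+\sin\beta_{ab}\,\nu_{ab}$, where $\nu_{ab}$ is the outer unit normal of $F_{ab}$ in $G_a$. Apply $d$ to $\cos\beta_{ab}=u_a\cdot u_b$. Since $u_a\cdot du_a=0$, we get
$$-\vartheta(\beta_{ab})=\nu_{ab}\cdot du_a+\nu_{ba}\cdot du_b.$$
The claim follows from Minkowski's relation $\sum_b\operatorname{vol}(F_{ab})\nu_{ab}=0$. $\square$

THEOREM 2.5 (Jessen [J1]). *The sequence $\mathcal P_3\xrightarrow{\Psi_2}\mathbb R\otimes S_2\xrightarrow{\delta}\Omega^1\to0$ is exact.*

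## 3. Functions on the line with polynomial increments

The functions in this section are arbitrary. The divided difference of $h:\mathbb R\to\mathbb R$ on a finite set $Z$ is
$$h[Z]=\sum_{z\in Z}\frac{h(z)}{\prod_{z'\in Z\setminus\{z\}}(z-z')}.$$
It vanishes on all $N$-element sets if and only if $h$ is a polynomial of degree at most $N-2$.

LEMMA 3.1. *Let $F$ be a real function on the $N$-element subsets of $\mathbb R$. Suppose that for every $(N+1)$-element set $Y$, the map $y\mapsto F(Y\setminus\{y\})$ is the restriction to $Y$ of an affine function. Then $F(Z)=h[Z]$ for some $h:\mathbb R\to\mathbb R$.*

*Proof.* Divided differences satisfy the hypothesis, since
$$h[Y\setminus\{y\}]=\sum_{z\in Y}\frac{(z-y)h(z)}{\prod_{z'\in Y\setminus\{z\}}(z-z')}.$$
Fix a set $Z_0$ of $N-1$ points. Put $h=0$ on $Z_0$, and $h(t)=F(Z_0\cup\{t\})\prod_{b\in Z_0}(t-b)$ elsewhere. After subtracting $h[\,\cdot\,]$, we may assume that $F$ vanishes on the sets containing $Z_0$.

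We show $F(Z)=0$ by induction on $|Z_0\setminus Z|$. Choose $b\in Z_0\setminus Z$ and put $Y=Z\cup\{b\}$. At least two points $y\in Z$ lie outside $Z_0$. For these, $F(Y\setminus\{y\})=0$ by induction. The affine function is therefore zero, and its value at $b$ is $F(Z)$. $\square$

PROPOSITION 3.2. *Let $m\ge2$ be an integer and $h:\mathbb R\to\mathbb R$. Suppose that for all $a>0$ and $s\in\mathbb R$, the function $h(at+s)-a^mh(t)$ is a polynomial in $t$ of degree at most $2m$. Then $h$ is a polynomial of degree at most $2m$.*

*Proof.* The operator $p(t)\mapsto p(2t)-2^mp(t)$ multiplies $t^i$ by $2^i-2^m$. Subtracting a polynomial of degree at most $2m$ from $h$, we can therefore arrange that
$$h(2t)=2^mh(t)+\kappa t^m,\qquad h(1)=0.$$
We show that now $h=0$. The polynomials $c_s(t)=h(t+s)-h(t)$ satisfy
$$c_{s+s'}(t)=c_s(t+s')+c_{s'}(t),\tag{3.1}$$
$$c_{2s}(2t)=2^mc_s(t)+\kappa\big((t+s)^m-t^m\big).\tag{3.2}$$

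Suppose all $c_s$ have degree at most $\ell$, and let $\gamma(s)$ be the coefficient of $t^\ell$. A translation of $t$ does not change this leading coefficient, so $\gamma$ is additive by (3.1). If $\ell\ge m$, then (3.2) gives $2^{\ell+1}\gamma=2^m\gamma$, and $\gamma=0$.

We may thus descend to $\ell=m-1$. There (3.2) gives $2^m\gamma(s)=2^m\gamma(s)+\kappa ms$, so $\kappa=0$.

It follows that the polynomial $p(t)=h(at)-a^mh(t)$ satisfies $p(2t)=2^mp(t)$. Hence $p(t)=h(a)t^m$, and
$$c_a(at)=a^mc_1(t)+h(a)\big((t+1)^m-t^m\big).$$
Comparing leading coefficients, we find for $a>0$ that
$$h(a)=a^{m-1}D(a),\qquad D(a)=\frac{\gamma(a)-a\gamma(1)}m .$$
The function $D$ is additive and vanishes on $\mathbb Q$. Therefore
$$c_1(t)=\big((t+1)^{m-1}-t^{m-1}\big)D(t)\qquad(t>0).$$
The polynomial $c_1$ vanishes at the positive rationals, so it is zero. As $m\ge2$, this forces $D=0$. Thus $h$ vanishes on $(0,\infty)$ and has period $1$, so $h=0$. $\square$

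*Remark.* For $m=1$ every derivation of $\mathbb R$ satisfies the hypothesis. This is the source of $\Omega^1$ in Theorem 2.5.

## 4. Main results: The values of the Dehn invariants

Put $A=\mathbb R\otimes S$, with graded pieces $A_j$, and let $E_j=\Psi_j(\mathcal P_{j+1})\subset A_j$.

PROPOSITION 4.1. *For even $j\ge4$,*
$$A_j=E_j+\sum_{0<i<j}A_iA_{j-i}.$$

We first need generators of $S_j$. Write $[z,z']$ for the determinant of $z,z'\in\mathbb R^2$. Call a tuple $(z_0,\dots,z_{j+1})$ *positive* if $[z_i,z_l]>0$ for all $i<l$. Let $C(z_0,\dots,z_{j+1})$ be the cone generated by vectors $n_1,\dots,n_j$ with
$$|n_k|^2=\frac{[z_{k-1},z_{k+1}]}{[z_{k-1},z_k][z_k,z_{k+1}]},\qquad n_k\cdot n_{k+1}=-\frac1{[z_k,z_{k+1}]},\qquad n_k\cdot n_l=0\quad(|k-l|>1).\tag{4.1}$$
Its congruence class is unchanged by $\mathrm{SL}_2(\mathbb R)$ and by positive rescalings of the $z_k$.

These cones occur in Euclidean orthoschemes. For $t_0<\dots<t_n$ put $x_k=t_k-t_{k-1}$. Let $O(t_0,\dots,t_n)\subset\mathbb R^n$ be the simplex with vertices $v_0=0$ and $v_k=v_{k-1}+\sqrt{x_k}\,e_k$. Then $|v_b-v_a|^2=t_b-t_a$ for $a<b$. The facet opposite $v_k$ has inner normal
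$$n_k=\frac{e_k}{\sqrt{x_k}}-\frac{e_{k+1}}{\sqrt{x_{k+1}}}\qquad(0\le k\le n),$$
where terms with index $0$ or $n+1$ are omitted. These normals satisfy (4.1) for
$$z_{-1}=(0,-1),\qquad z_k=(1,t_k)\quad(0\le k\le n),\qquad z_{n+1}=(0,1).\tag{4.2}$$
A positive tuple lies in an open half-plane, so it can be moved to one of the form $((1,t_k))_k$. In particular, (4.1) is always the Gram matrix of independent vectors.

LEMMA 4.2. *The cones $C(z_0,\dots,z_{j+1})$ span $S_j$ modulo products.*

*Proof.* Fix $u\ne0$ in a space $W$ of dimension $j$. We claim that $\operatorname{St}(W)$ is spanned by cones on bases $u_1=u,u_2,\dots,u_j$ with this property: the orthogonal projection of $u_k$ to $\operatorname{span}(u_{k+1},\dots,u_j)$ is a multiple of $u_{k+1}$.

By (2.2), $\operatorname{St}(W)$ is spanned by the cones $\mathbb R_+u+C'$, where $C'$ lies in a hyperplane $W'\not\ni u$. The map $[C']\mapsto[\mathbb R_+u+C']$ is well defined on $\operatorname{St}(W')$. The claim follows by induction, applied to $W'$ and the projection of $u$. If that projection is zero, use any nonzero vector of $W'$.

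For such a basis, subtracting from each $u_k$ its projection gives an orthogonal basis $u'_k\in\operatorname{span}(u_k,u_{k+1})$, with $u_j'=u_j$. The basis $(n_k)$ dual to $(u_k)$ thus satisfies $n_k\in\operatorname{span}(u'_{k-1},u'_k)$. So its Gram matrix is tridiagonal. By polarity, cones with tridiagonal Gram matrix span $S_j$.

If some $n_k\cdot n_{k+1}$ is zero, the cone is a product. Otherwise rescale the generators so that every $n_k\cdot n_{k+1}=-1$. This changes the class at most by a sign. Choose $[z_0,z_1]=1$ and put $z_{k+1}=|n_k|^2z_k-z_{k-1}$. For $i<l$, the determinant $[z_i,z_l]$ equals the Gram determinant of $n_{i+1},\dots,n_{l-1}$, since both satisfy the same recursion. Hence the tuple is positive and (4.1) holds. $\square$

*Proof of Proposition* 4.1. Put $j=2m$ and $N=j+2$. Let $\lambda:S_j\to\mathbb R$ be a $\mathbb Q$-linear map that vanishes on products and whose $\mathbb R$-linear extension vanishes on $E_j$. We must show that $\lambda=0$. By Lemma 4.2 it suffices to show that $f(z)=\lambda[C(z)]$ vanishes on positive $N$-tuples.

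*Step* 1. The normal cones at the vertices of $O(t_0,\dots,t_j)$ tile $\mathbb R^j$, so their classes sum to zero. All except those at $v_0$ and $v_j$ are products. Every positive tuple can be moved to the form $(z_{-1},z_0,\dots,z_j)$ of (4.2). Consequently, for every positive tuple,
$$f(z_1,\dots,z_{N-1},-z_0)=-f(z_0,\dots,z_{N-1}).\tag{4.3}$$
Define
$$F(z_0,\dots,z_{N-1})=\frac{f(z_0,\dots,z_{N-1})}{\big([z_0,z_1]\cdots[z_{N-2},z_{N-1}]\,[z_0,z_{N-1}]\big)^{1/2}} .$$
This is positively homogeneous of degree $-1$ in each argument. Its denominator is unchanged by the shift in (4.3).

Two positive tuples that span the same $N$ lines differ by such shifts and by positive rescalings. Hence $F$ extends uniquely to a *symmetric* function of $N$ pairwise independent vectors with $F(cz_0,z_1,\dots)=c^{-1}F(z_0,z_1,\dots)$ for all real $c\ne0$. The extension is $\mathrm{SL}_2(\mathbb R)$-invariant.

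*Step* 2. Consider $O(t_0,\dots,t_n)$ with $n=j+1$. The normal cone of the edge $v_av_b$ is an orthogonal product of cones of dimensions $a$, $b-a-1$ and $n-b$. So $\lambda$ vanishes on it unless $(a,b)$ is $(0,1)$, $(n-1,n)$ or $(0,n)$. Since $\lambda$ annihilates $E_j$, in the notation (4.2) we get
$$\sqrt{x_1}\,f(z_1,\dots,z_{n+1})+\sqrt{x_n}\,f(z_{-1},\dots,z_{n-1})+\sqrt{t_n-t_0}\,f(z_0,\dots,z_n)=0.$$
Divide by $\sqrt{x_1\cdots x_n}$ and use $z_{-1}=-z_{n+1}$. The square roots disappear:
$$F(z_1,\dots,z_{n+1})-F(z_{n+1},z_0,\dots,z_{n-1})+(t_n-t_0)F(z_0,\dots,z_n)=0.$$
With $p=z_n$, $q=z_{n+1}$, $r=z_0$ and $U=(z_1,\dots,z_{n-1})$, this reads
$$[p,q]F(p,q,U)+[q,r]F(q,r,U)+[r,p]F(r,p,U)=0.\tag{4.4}$$
Equation (4.4) is invariant under $\mathrm{SL}_2(\mathbb R)$ and under nonzero rescalings, and it is alternating in $p,q,r$. It therefore holds for any $N+1$ pairwise independent vectors among which $p,q,r$ are consecutive on the projective line.

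*Step* 3. Restrict $F$ to vectors $(1,t)$, and view it as a function on $N$-element subsets of $\mathbb R$. For $s_0<\dots<s_N$, let $F_k$ be its value with $s_k$ omitted. By (4.4),
$$(s_k-s_{k-1})F_{k+1}+(s_{k+1}-s_k)F_{k-1}=(s_{k+1}-s_{k-1})F_k .$$
So the points $(s_k,F_k)$ are collinear. By Lemma 3.1, $F(Z)=h[Z]$ for some $h$.

Since $f$ is invariant under $t\mapsto at+s$ for $a>0$, we have $F(aZ+s)=a^{-N/2}F(Z)$. The divided difference of $t\mapsto h(at+s)$ on $Z$ is therefore
$$a^{N-1}F(aZ+s)=a^m\,h[Z].$$
Thus $h(at+s)-a^mh(t)$ is a polynomial of degree at most $N-2=2m$. By Proposition 3.2 so is $h$. Hence $F=0$ and $f=0$. $\square$

*Proof of Theorem* B. Let $B\subset A$ be the $\mathbb R$-subalgebra generated by $E_2,E_4,\dots$. By Lemma 2.4, $\delta B=0$. By Theorem 2.5 we can choose $y_\iota\in A_2$ such that the $\delta y_\iota$ form a basis of $\Omega^1$, and then the $y_\iota$ and $E_2$ span $A_2$. Proposition 4.1 and induction on the degree show that $B$ and the $y_\iota$ generate $A$.

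Write $\delta a=\sum_\iota\delta y_\iota\cdot\partial_\iota a$. Each $\partial_\iota$ is a derivation of $A$ that kills $B$, sends $y_\iota$ to $1$ and kills the other $y$'s. Suppose $\sum b_Iy^I=0$ with $b_I\in B$. Applying $\partial^I$ for a monomial $y^I$ of top degree gives $I!\,b_I=0$. By descent all $b_I$ vanish, so $A$ is the polynomial ring $B[y_\iota]$.

Since $\Omega^p=\bigwedge^p_{\mathbb R}\Omega^1$, the complex $(\Omega^\bullet\otimes S,\delta)$ is, up to signs, the de Rham complex of this polynomial ring over $B$. In characteristic zero that complex is a resolution of $B$.

It remains to show that $B_j\subset\Psi_j(\mathcal P_n)$. The space $B_j$ is spanned by products $\Psi_{j_1}(P_1)\cdots\Psi_{j_r}(P_r)$, where $P_l\subset\mathbb R^{j_l+1}$, the $j_l\ge2$ are even, and $\sum j_l=j$. Odd codimensions contribute nothing to (2.1), so this product equals $\Psi_j(P_1\times\dots\times P_r)$. The latter polytope has dimension $j+r\le3j/2\le n$. Multiplying it by a unit cube brings the dimension to $n$ without changing $\Psi_j$. $\square$

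## 5. Application to Hadwiger's conditions

Let $\tau=(1+\sqrt5)/2$. Choose unit vectors $r_1,\dots,r_4\in\mathbb R^4$ with
$$r_1\cdot r_2=-\frac1{\sqrt2},\qquad r_2\cdot r_3=-\frac12,\qquad r_3\cdot r_4=\frac1{2\tau}=\cos\frac{2\pi}5,$$
and all other pairs orthogonal. They exist because the leading minors $1,\frac12,\frac14,\frac18(2-\tau^{-2})$ are positive. Let $X\in S_4$ be the class of the cone they generate.

PROPOSITION 5.1 (cf. [Du-S]). *$\Delta X=0$ and $X\ne0$.*

*Proof.* The two-dimensional faces of the cone have angles in $\pi\mathbb Q$, so $\Delta X=0$.

*Step* 1. Twist the sequence of Theorem 2.3 for $n=4$ by the character $\det$. Its three connecting maps compose to
$$\beta:H_3(\mathrm O(4);\det)\to H_0(\mathrm O(4);L_4\otimes\det)=S_4 .$$
This map is injective if $H_{4-w}(\mathrm O(4);L_w\otimes\det)=0$ for $w=1,2,3$. By Shapiro's lemma and the Künneth formula,
$$H_*(\mathrm O(4);L_w\otimes\det)=H_*(\mathrm O(w);\operatorname{St}(\mathbb R^w))\otimes H_*(\mathrm O(4-w);\det).$$
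For odd $w$ this vanishes, because the central element $-1\in\mathrm O(4-w)$ acts by $-1$.

For $w=2$, the group $H_*(\mathrm O(2);\det)$ is the odd part of $\bigwedge^*(\mathrm{SO}(2)\otimes_{\mathbb Z}\mathbb Q)$. In the twisted sequence for $n=2$ the middle term again has no homology. Hence $H_p(\mathrm O(2);\operatorname{St}(\mathbb R^2))\cong H_{p+1}(\mathrm O(2);\det)$, which vanishes for odd $p$. The product thus lives in odd degrees, and $\beta$ is injective.

*Step* 2. Let $\Gamma$ be the Coxeter group $[4,3,5]$, generated by the reflections in the faces of a compact tetrahedron in hyperbolic space. The reflections $s_i$ along the $r_i$ satisfy its relations. They define $\rho:\Gamma\to\mathrm O(4)$.

The tessellation by chambers gives an exact chain complex $0\to C_3\to\dots\to C_0\to\mathbb Q\to0$. Each simplex of dimension below three has a finite stabilizer, containing a reflection that fixes the simplex pointwise. So $C_i\otimes\det$ has no $\Gamma$-homology for $i<3$. Hence $H_3(\Gamma;\det)$ is spanned by one class $\eta$, which the connecting maps send to the chamber.

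Each vertex of the chamber is fixed by three generators. Send it to the line orthogonal to the corresponding three $r_i$, and extend equivariantly. This gives a chain map $C_i\to L_{i+1}$. Therefore $\beta(\rho_*\eta)$ is, up to sign, the polar of $X$. It remains to show that $\rho_*\eta\ne0$.

*Step* 3. Let $\sigma$ be an automorphism of $\mathbb C$ that fixes $\sqrt2$ and negates $\sqrt5$. It sends $1/(2\tau)$ to $-\cos(\pi/5)$. So the vectors $\sigma r_i\in\mathbb C^4$ have the Gram matrix of the hyperbolic tetrahedron. Thus $\sigma\rho$ is conjugate to the inclusion $\Gamma\subset\mathrm O(3,1)\subset\mathrm O(4,\mathbb C)$.

Identify $\mathbb C^4$ with the $2\times2$ matrices, with quadratic form $-\det$. Then $\mathrm{SO}(4,\mathbb C)$ consists of the maps $M\mapsto g_1Mg_2^{\mathsf T}$ with $g_1,g_2\in\mathrm{SL}_2(\mathbb C)$. The identity component of $\mathrm O(3,1)$ is given by $g_2=\bar g_1$.

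Let $v$ be the difference of the two pullbacks of the hyperbolic volume class in $H^3(\mathrm{PSL}_2(\mathbb C);\mathbb R)$. Transposition has determinant $-1$ and exchanges the two factors. So $v$ defines a functional on $H_3(\mathrm O(4,\mathbb C);\det)$.

Take a torsion-free, orientation preserving subgroup of finite index in $\Gamma$. Complex conjugation reverses hyperbolic orientation. Hence the value of $v$ on the fundamental class of this subgroup is $\pm2$ times its covolume, which is nonzero. That class maps to a multiple of $\eta$, so $\rho_*\eta\ne0$. $\square$

COROLLARY 5.2. *Let $n\ge6$. As $(P,Q)$ runs over the pairs of polyhedra in $\mathbb R^n$ that satisfy Hadwiger's conditions, $\Psi_4(P)-\Psi_4(Q)$ runs exactly over*
$$\mathbb R\otimes\ker(\Delta:S_4\to\Theta\otimes\Theta).$$
*This space is nonzero.*

*Proof.* In a chain defining $\Phi_k$, the dihedral angle of $N(F_l)$ along $N(F_{l-1})$ is $\pi-\alpha_l$. So $(-1)^k\Phi_k$ is obtained from $\Psi_{2k}$ by applying $\Delta$ $k$ times. The case $k=2$ gives one inclusion.

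Conversely, let $\xi\in\mathbb R\otimes\ker\Delta$, so that $\delta\xi=0$. The $\Psi_i$ have distinct degrees of homogeneity. Some integer combination of dilations therefore kills every $\Psi_i$ with $i\ne4$ and multiplies $\Psi_4$ by an integer $c\ne0$. Theorem B gives an element of $\mathcal P_n$ with $\Psi_4=\xi/c$. Applying the combination to it yields a difference $[P]-[Q]$ with $\Psi_4=\xi$ and all $\Phi_k=0$.

The last assertion is Proposition 5.1. $\square$

*Remark.* By Dupont's exact sequence for spherical tetrahedra, this kernel is isomorphic to $H_3(\mathrm{SU}(2);\mathbb Q)$, which is infinite-dimensional [Du2].

## 6. A simplex in dimension five

*Proof of Theorem* A. Since $\mu^2=\tau^3$ and $1+\mu^2=2\tau^2$, the inner unit normals $n_0,\dots,n_5$ of $T$ are
$$-e_1,\quad\frac{e_1-e_2}{\sqrt2},\quad\frac{e_2-\mu e_3}{\sqrt2\,\tau},\quad\frac{\mu e_3-e_4}{\sqrt2\,\tau},\quad\frac{e_4-e_5}{\sqrt2},\quad e_5 .$$
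The scalar products of consecutive normals are
$$-\frac1{\sqrt2},\quad-\frac1{2\tau},\quad-\frac\tau2,\quad-\frac1{2\tau},\quad-\frac1{\sqrt2},$$
and all others vanish. So the dihedral angles are $\frac\pi4,\frac{2\pi}5,\frac\pi5,\frac{2\pi}5,\frac\pi4$ and right angles. A product with a cube adds only right angles. Hence $\Phi_k(T\times[0,1]^{n-5})=0$ for all $k\ge1$.

By (2.1), $\Psi_4$ vanishes on cubes and $\Psi_4(T\times[0,1]^{n-5})=\Psi_4(T)$. It suffices to prove that $\Psi_4(T)\ne0$.

The normal cone of an edge is congruent to the cone on four of the $n_k$. If these are not consecutive, the cone is an orthogonal product. It then has either a factor of odd dimension or a planar factor with angle in $\pi\mathbb Q$, so its class is zero.

The quadruples $(n_0,n_1,n_2,n_3)$ and $(n_5,n_4,n_3,n_2)$ generate congruent cones, of class $X_1$ say. Both belong to edges of length $1$. The quadruple $(n_1,n_2,n_3,n_4)$, of class $X_2$, belongs to an edge of length $(4+\mu^{-2})^{1/2}=\mu$. Thus
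$$\Psi_4(T)=2\otimes X_1+\mu\otimes X_2 .$$
As $\mu$ is irrational, it is enough to show that $X_1\ne0$. We show that $X_1=\pm3X$.

Orient $\mathbb R^4$ by $r_1,\dots,r_4$, and write $\langle v_1,\dots,v_4\rangle$ for the image of a symbol in $S_4$. Then $X=\langle r_1,r_2,r_3,r_4\rangle$. Applying a reflection to all entries changes the sign of a symbol. For coplanar $u,v,w$, relation (2.2) gives
$$\langle\dots,u,v,\dots\rangle=\langle\dots,u,w,\dots\rangle+\langle\dots,w,v,\dots\rangle.\tag{6.1}$$

Put $r=s_3r_4=r_4-\tau^{-1}r_3$. Then $r\cdot r_1=0$, $r\cdot r_2=1/(2\tau)$ and $r\cdot r_4=\tau/2$. So $(r_1,r_2,-r,r_4)$ has the same Gram matrix as $(n_0,n_1,n_2,n_3)$. By (6.1),
$$\pm X_1=\langle r_1,r_2,r,r_4\rangle=\langle r_1,r_2,r,r_3\rangle+X.$$
Apply $s_3$, exchange two entries, and use (6.1):
$$\langle r_1,r_2,r,r_3\rangle=\langle r_1,r_2+r_3,r_3,r_4\rangle=\langle r_1,r_2+r_3,r_2,r_4\rangle+X.$$
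Do the same with $s_2$, writing $r'=s_2r_1=r_1+\sqrt2\,r_2$:
$$\langle r_1,r_2+r_3,r_2,r_4\rangle=\langle r',r_2,r_3,r_4\rangle=\langle r',r_1,r_3,r_4\rangle+X.$$
The last symbol is zero, because $r_1$ is orthogonal to $r',r_3,r_4$ and $S_1=0$. Hence $X_1=\pm3X$, which is nonzero by Proposition 5.1. $\square$

## 7. Open questions

*Question* 1. Does Theorem B hold for all $n>j$? By its proof, this is equivalent to $E_aE_b\subset E_{a+b}$ for all even $a,b\ge2$. The first case not covered is $j=4$, $n=5$.

*Question* 2. Which convex polytopes in $\mathbb R^5$ with all dihedral angles in $\pi\mathbb Q$ are equidecomposable with a cube? In lower dimensions all of them are, by [Sy] and [J2].

## References

[A] S. Alesker, Continuous rotation invariant valuations on convex sets, *Ann. of Math.* 149 (1999), 977–1005.

[B] V. G. Boltianskii, *Hilbert's Third Problem*, Wiley, New York, 1978.

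[C-Z] J. Campbell and I. Zakharevich, Hilbert's third problem and a conjecture of Goncharov, arXiv:1910.07112.

[Du1] J. L. Dupont, Algebra of polytopes and homology of flag complexes, *Osaka J. Math.* 19 (1982), 599–641.

[Du2] J. L. Dupont, *Scissors Congruences, Group Homology and Characteristic Classes*, World Scientific, 2001.

[Du-S] J. L. Dupont and C.-H. Sah, Three questions about simplices in spherical and hyperbolic 3-space, in *The Gelfand Mathematical Seminars 1996–1999*, Birkhäuser, 2000.

[G-I] A. A. Gaifullin and L. Ignashchenko, Dehn invariant of flexible polyhedra, arXiv:1710.11247.

[Go] A. B. Goncharov, Euclidean scissor congruence groups and mixed Tate motives over dual numbers, arXiv:math/0401354.

[H] H. Hadwiger, Zum Problem der Zerlegungsgleichheit $k$-dimensionaler Polyeder, *Math. Ann.* 127 (1954), 170–174.

[J1] B. Jessen, The algebra of polyhedra and the Dehn–Sydler theorem, *Math. Scand.* 22 (1968), 241–256.

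[J2] B. Jessen, Zur Algebra der Polytope, *Nachr. Akad. Wiss. Göttingen Math.-Phys. Kl. II* (1972), 47–53.

[L-L] N. Lev and B. Liu, Multi-tiling and equidecomposability of polytopes by lattice translates, arXiv:1804.09920.

[Mc-Sch] P. McMullen and R. Schneider, Valuations on convex bodies, in *Convexity and Its Applications*, Birkhäuser, 1983, 170–247.

[R] D. Rudenko, On the Goncharov depth conjecture and a formula for volumes of orthoschemes, *J. Amer. Math. Soc.* 36 (2023).

[Sa] C.-H. Sah, *Hilbert's Third Problem: Scissors Congruence*, Pitman, 1979.

[Sy] J.-P. Sydler, Conditions nécessaires et suffisantes pour l'équivalence des polyèdres de l'espace euclidien à trois dimensions, *Comment. Math. Helv.* 40 (1965), 43–80.
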